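\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{lem}[definition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mc}{\mathcal}
\newcommand{\bs}{\boldsymbol}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\Sn}{\mathscr{S}_{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{On Khintchine's theorem for arbitrary analytic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a null set, the simultaneously $\psi$-approximable points on any connected analytic submanifold of $\R^n$, for any non-increasing function $\psi$. We assume no non-degeneracy and no Diophantine condition. The answer is a Khintchine series, corrected by the rational subspaces that lie near the affine hull of the manifold. We give two applications. The first is a necessary and sufficient condition for an affine subspace to be of Khintchine type, or of strong Khintchine type, in terms of a sum of reciprocals of fractional parts. This settles the limit cases left by Huang and Liu, Fregoli, and Huang. The second shows that Khintchine type, unlike extremality, need not pass from an affine subspace to the manifolds that span it. It does so for all subspaces of dimension $d$ precisely when $d(n-d)\leq n$. We also prove that all smooth planar curves with non-zero curvature are of strong Khintchine type.
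\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}

The symbols $\ll$, $\gg$, $\asymp$ and $O$ have their usual meaning. Implied constants may depend on the dimension and on the piece of manifold under consideration. We write $|\cdot|$ for Euclidean norms and the associated operator norms, $|\cdot|_\infty$ for the maximum norm, and $\|\bs y\|$ for the distance, in the maximum norm, from $\bs y$ to the nearest integer vector. We put $\tilde{\bs y}:=(1,\bs y)$ and $e(x):=\exp(2\pi ix)$. Lebesgue measure on any Euclidean space is denoted by $\Vol$. A \emph{manifold} is a connected real analytic submanifold of $\R^n$ of positive dimension, and ``almost every'' refers to its volume.

Let $\Lambda$ be a lattice in a Euclidean space. A linear subspace $V$ is \emph{rational} if it is spanned by $\Lambda\cap V$. We write $\det V$ for the covolume of $\Lambda\cap V$ in $V$, with $\det\{0\}=1$, and $\pi_V$ for the orthogonal projection onto $V^\perp$. When $\Lambda=\Z^{n+1}$, we call this covolume the height $H(V)$. Recall that $H(V)=H(V^\perp)\geq1$.

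\subsection{Main result}

In this paper we prove a form of Khintchine's theorem that holds on every manifold. For $\psi:\N\to(0,1]$ let
$$\Sn(\psi):=\{\bs y\in\R^n:\|q\bs y\|<\psi(q)\text{ for infinitely many }q\in\N\}.$$
For non-increasing $\psi$, Khintchine's theorem states that this set is null or has full measure according as $\sum_q\psi(q)^n$ converges or diverges. The same is true on every manifold that lies in no hyperplane. The divergence case is due to Beresnevich \cite{Ber} and the convergence case to Beresnevich and Yang \cite{BY} (see also \cite{BD}). On the remaining manifolds the statement can fail, and our aim is to find what takes its place.

Let $\mc M$ be a manifold and let $\HH$ be its affine hull. We set $d:=\dim\HH$ and $m:=n-d$. After permuting the coordinates, we have
\begin{equation}\label{eq:H}
\HH=\{(\bs x,\tilde{\bs x}\tilde{\bs A}):\bs x\in\R^d\},\qquad\tilde{\bs A}=\binom{\bs\alpha_0}{\bs A}\in\R^{(d+1)\times m},
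\end{equation}
where $\bs\alpha_0$ is a row vector. We begin with the special case in which no correction is needed.

\begin{prop}\label{prop:generic}
Suppose that for some $0<\omega<n$ we have $\|\tilde{\bs A}\bs j\|\gg|\bs j|^{-\omega}$ for all $\bs j\in\Z^m\setminus\{\bs0\}$. Let $\psi$ be non-increasing. Then, almost no or almost every point of $\mc M$ lies in $\Sn(\psi)$, according as $\sum_q\psi(q)^n$ converges or diverges.
\end{prop}

The case $\mc M=\HH$ was proved by Huang \cite[Theorem 2.1]{Hua}. When the hypothesis fails, $\HH$ may come very close to rational subspaces, and these supply additional rational points. To measure this effect, for a rational subspace $V\subset\R^{n+1}$ we set
$$\delta_V(\bs y):=\frac{|\pi_V\tilde{\bs y}|}{|\tilde{\bs y}|},\qquad\delta_V(\HH):=\sup_{\bs y\in\HH}\delta_V(\bs y).$$
Thus, $\delta_V(\HH)$ is the norm of $\pi_V$ on the linear span $\tilde\HH$ of $\{1\}\times\HH$. We fix any $\theta\in[1/2,1)$.

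\begin{definition}
A rational subspace $V\neq\{0\}$ of $\R^{n+1}$ is \emph{close} to $(q,\bs y)\in\N\times\HH$ if
$$\delta_V(\bs y)\leq\frac{\psi(q)}q\qquad\text{and}\qquad\delta_V(\HH)\leq\frac{\psi(q)^\theta}q.$$
We set
$$\Psi(q,\bs y):=\max\left\{\frac{\psi(q)^{\dim V-1}}{H(V)}:V\text{ is close to }(q,\bs y)\right\}.$$
\end{definition}

The choice $V=\R^{n+1}$ gives $\Psi(q,\bs y)\geq\psi(q)^n$. The function $\Psi$ increases with $\psi$, and it is non-increasing in $q$ when $\psi$ is. It depends on $\mc M$ only through $\HH$. Our main result reads as follows.

\begin{theorem}\label{thm:main}
Let $\mc M\subset\R^n$ be any manifold and let $\psi:\N\to(0,1]$ be non-increasing. Then, for almost every $\bs y\in\mc M$ we have
$$\bs y\in\Sn(\psi)\quad\Longleftrightarrow\quad\sum_{q=1}^{\infty}\Psi(q,\bs y)=\infty.$$
\end{theorem}

If $\HH=\R^n$, then $\Psi(q,\bs y)=\psi(q)^n$ for $q\geq2$, and we recover the analytic case of \cite{Ber} and \cite{BY}. If $\HH$ is rational, then $\Psi(q,\bs y)\asymp\psi(q)^d$. In general, the dependence on $\bs y$ cannot be removed, as Theorem \ref{thm:inherit} $iii)$ will show. The problem of finding a criterion for a given function $\psi$ on a given affine subspace was posed, for dual approximation, in \cite[Problem 5]{BBKM}.

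Let us describe the proof. As in \cite{BY}, we cut the manifold into short pieces, and we discard a few of them by the non-divergence estimate of Kleinbock and Margulis \cite{KM}. In \cite{BY}, the lattice attached to each remaining piece is dense in every direction. For a degenerate manifold this may fail on all pieces. We show that either the pieces carry very few rational points, or there is one rational subspace along which all these lattices are dense. In the second case we pass to the quotient by this subspace and start again. For divergence, we use a pigeonhole argument along the tangent line, in the spirit of \cite{BLVV}. We then replace the usual ubiquity argument by a count of the gaps of the set of non-approximable points.

\subsection{Applications I}

We first turn to affine subspaces.

\begin{definition}
A submanifold of $\R^n$ is of \emph{Khintchine type} (for convergence) if almost none of its points lies in $\Sn(\psi)$, whenever $\psi$ is non-increasing and $\sum_q\psi(q)^n<\infty$. It is of \emph{strong Khintchine type} if this also holds for non-monotonic $\psi$.
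\end{definition}

We need no divergence counterpart of this definition. Indeed, since $\Psi\geq\psi^n$, Theorem \ref{thm:main} contains the divergence half of Khintchine's theorem on every manifold. For affine subspaces this was expected \cite{Alv,Hua,RSS}.

Huang and Liu \cite{HL} showed that $\HH$ is of Khintchine type, or of strong Khintchine type, when a multiplicative exponent of $\tilde{\bs A}$, or of $\bs A$, lies below a certain value. Fregoli \cite{Fre} asked what makes a subspace of (strong) Khintchine type, and reached that value under a further logarithmic condition. Huang \cite[Theorems 2.1 and 2.2]{Hua} later located the threshold for Khintchine type between two powers of the logarithm. He proved that $\HH$ is of Khintchine type if $|\bs j|^n\|\tilde{\bs A}\bs j\|\gg(\log|\bs j|)^{1+\eps}$, and that it is not if $|\bs j|^n\|\tilde{\bs A}\bs j\|<(\log|\bs j|)^{-n-\eps}$ infinitely often. The strong property for coordinate subspaces is studied in \cite{Jia}.

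We give the exact answer to both questions. For a real matrix $\bs B$ with $m$ columns, we consider the following sum of reciprocals of fractional parts, where $1/0:=\infty$.
$$\sigma(\bs B):=\sum_{\bs j\in\Z^m\setminus\{\bs0\}}\frac1{|\bs j|^n\,\|\bs B\bs j\|}.$$

\begin{theorem}\label{thm:affine}
Let $\HH$ be as in (\ref{eq:H}), with $d\geq1$. Then,
\begin{itemize}
\item[$i)$] $\HH$ is of Khintchine type if and only if $\sigma(\tilde{\bs A})<\infty$;
\item[$ii)$] $\HH$ is of strong Khintchine type if and only if $\sigma(\bs A)<\infty$.
\end{itemize}
\end{theorem}

\subsection{Applications II}

Kleinbock \cite{Kle} proved that a manifold is extremal if and only if its affine hull is. It is natural to ask whether Khintchine type is inherited in the same way (see the survey \cite{Gho} for questions of this kind). Let $l(\mc M)$ be the least $l$ such that, at some point, the derivatives of orders $1,\dotsc,l$ of a chart of $\mc M$ span the direction of $\HH$. By analyticity, this then happens at almost every point. We have $l(\HH)=1$ and $l(\mc M)\leq d$, with equality for curves.

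\begin{theorem}\label{thm:inherit}
Let $\mc M$ be a manifold with affine hull (\ref{eq:H}).
\begin{itemize}
\item[$i)$] If $\sigma(\tilde{\bs A})=\infty$, then $\mc M$ is not of Khintchine type.
\item[$ii)$] If $\sigma(\tilde{\bs A})<\infty$ and $l(\mc M)(n-d)\leq n$, then $\mc M$ is of Khintchine type.
\item[$iii)$] Whenever $d(n-d)>n$, some $d$-dimensional affine subspace of $\R^n$ of Khintchine type is the affine hull of a polynomial curve that is not of Khintchine type.
\end{itemize}
\end{theorem}

Hence, inheritance holds for all subspaces of dimension $d$ exactly when $d(n-d)\leq n$. In particular, for $n\leq4$ a manifold is of Khintchine type if and only if $\sigma(\tilde{\bs A})<\infty$. The first counterexample is a parabola in a plane of $\R^5$.

Finally, we consider the strong property for curved manifolds. It is known under curvature conditions that exclude curves \cite{BVVZ,DRV,Sim}, and Huang \cite{Hua2} proved it for the parabola. By a separate argument, we treat all planar curves.

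\begin{theorem}\label{thm:planar}
Every $C^\infty$ curve in $\R^2$ whose curvature is non-zero almost everywhere is of strong Khintchine type.
\end{theorem}

For smooth curves, this removes monotonicity from the Lebesgue measure theorem of Vaughan and Velani \cite{VV}. Together with Theorem \ref{thm:affine}, it classifies the manifolds of strong Khintchine type in the plane. We do not settle the strong property for curved manifolds when $n\geq3$.

\section{Proof of Theorem \ref{thm:main}}

\subsection{Preliminaries}

Let $\Lambda$ be a lattice in a Euclidean space of dimension $N$, and let $K$ be a symmetric convex body with successive minima $\lambda_i$. It is classical that $\#(\Lambda\cap K)\asymp\prod_i\max\{1,\lambda_i^{-1}\}$. Together with Minkowski's second theorem and Mahler's transference theorem \cite[Chapter VIII]{Cas}, this gives the following standard facts.

\begin{lem}\label{lem:gon}
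With constants depending only on $N$, we have the following.
\begin{itemize}
\item[$i)$] $\#(\Lambda\cap(z+RK))\ll R^N\#(\Lambda\cap K)$ for all $z$ and all $R\geq1$.
\item[$ii)$] Let $V$ be rational, and let $\lambda_1\leq\dotsb\leq\lambda_r$ be the minima of $K\cap V$ with respect to $\Lambda\cap V$. Then,
$$\#(\Lambda\cap K\cap V)\asymp\frac{\Vol(K\cap V)}{\det V}\prod_{i=1}^r\max\{1,\lambda_i\},$$
and $\Lambda\cap V$ has a fundamental domain in $V$ that is contained in $N\lambda_rK$.
\item[$iii)$] $\#(\Lambda\cap K)\ll\#(\Lambda^*\cap K^*)\Vol K/\det\Lambda$, where $\Lambda^*$ is the dual lattice and $K^*$ is the polar body.
\end{itemize}
\end{lem}

Next, we reduce to curves. Let $\varphi:\Omega\to\mc M$ be an analytic chart defined on a ball, and let $u_0\in\Omega$. The image of $\varphi$ spans $\HH$. Take a path in $\Omega$ through $u_0$ and through $d+1$ points with affinely independent images. Approximating it by polynomials, we find an analytic path $\gamma$ through $u_0$ such that $\varphi\circ\gamma$ spans $\HH$. The same holds for all translates $\gamma+z$ with $|z|<r$, if $r$ is small. Suppose that each translate meets a Borel set $\mc Z$ for a null set of times. By Fubini's theorem, $\mc Z$ is then null in the ball of radius $r$ about $\gamma(x)$ for almost every $x$, and hence it is null near $u_0$.

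It is therefore enough to prove the theorem for $\bs y=f(x)$ and almost every $x$, where $f$ is an analytic curve spanning $\HH$. Every arc of $f$ also spans $\HH$, so the problem is local. Discarding the zeros of $f'$ and permuting the coordinates, we may assume that $f(x)=(x,f_2(x),\dotsc,f_n(x))$ near a short compact interval $I$.

\subsection{The convergence part}

Let $E$ be a Euclidean space of dimension at most $n+1$, let $\Lambda\subset E$ be a lattice, and let $L:\tilde\HH\to E$ be a linear map. We denote by $s_1\geq s_2\geq0$ the two largest singular values of $L$, and we set $g:=L\tilde f$. For $C\geq2$ let
$$N_C(x):=\int_{1/C}^{C}\#\{z\in\Lambda:|z-ag(x)|\leq C\}\,da.$$
With $V$ ranging over all rational subspaces of $E$, we also set
$$D(x,C',\ell):=\max\left\{\frac1{\det V}:|\pi_Vg(x)|\leq C',\ \ell|\pi_VL|\leq1\right\},\qquad D_*:=\max_V\frac1{(1+|\pi_VL|)\det V}.$$
The following counting result is the main step.

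\begin{prop}\label{prop:count}
Every point in the domain of $f$ is the centre of a compact interval $I$ with the following property. For each $C\geq2$ there are $c,C',X_0>0$ such that, for all $E,\Lambda,L$ as above and all $X\geq X_0$, there exist $\ell\in[1/X,1]$ and $\mc E\subset\R$ for which
\begin{itemize}
\item[$i)$] $\Vol\mc E\ll X^{-c}$, and $\mc E$ is a union of intervals of length at least $\min\{s_2^{-2/3},1/X\}$;
\item[$ii)$] for all $x_0\in I$ we have
$$\int_{\{x\in I\setminus\mc E:\,|x-x_0|\leq\ell\}}N_C(x)\,dx\ll\ell\left(D(x_0,C',\ell)+X^{-c}D_*\right).$$
\end{itemize}
The implied constants depend only on $f$, $I$ and $C$.
\end{prop}

The proof is given in Section \ref{sec:count}. We now deduce that $f(x)\notin\Sn(\psi)$ for almost every $x\in I$ at which the series converges. We may assume that it converges at some $x^*$. By monotonicity, $q\Psi(q,f(x^*))$ is then bounded, and $\psi(q)\leq q^{-1/n}$ for large $q$. In the rest of this subsection, constants may depend on $\psi$.

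Let $t$ be large, let $Q:=2^t$, and let $\eps:=\psi(Q)$. Let $\mc A_t$ be the set of $x\in I$ such that $\|qf(x)\|<\eps$ for some $Q\leq q<2Q$. If $f(x)\in\Sn(\psi)$, then $x$ lies in infinitely many $\mc A_t$. We apply Proposition \ref{prop:count} with
$$E=\R^{n+1},\qquad\Lambda=\eps^{-1}\Z^{n+1},\qquad Lv=\frac Q\eps v,\qquad X=Q^{(1-\theta)/n}\leq\eps^{\theta-1},$$
and $C=3+\sqrt n+\max_I|\tilde f|$. We obtain $\ell_t$ and $\mc E_t$, and we may take $C'=2^j$ with $j\in\N$. For $x\in\mc A_t$, the range $q/Q\leq a\leq(q+\eps)/Q$ shows that $N_C(x)\geq\eps/Q$. Moreover,
$$\frac Q\eps\cdot\frac1{\det V}=\frac{Q\eps^{\dim V-1}}{H(V)},\qquad|\pi_VL|=\frac Q\eps\,\delta_V(\HH).$$

A subspace $V$ occurring in $D(x,C',\ell_t)$ satisfies $\delta_V(f(x))\leq2^j\eps/Q$ and $\delta_V(\HH)\leq X\eps/Q\leq\eps^\theta/Q$. So it is non-zero and close to $(2^{t-j},f(x))$, and
$$\frac Q\eps D(x,C',\ell_t)\leq\mu_t(x):=2^t\Psi(2^{t-j},f(x)).$$
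The term of $(Q/\eps)D_*$ belonging to $V$ is $q'\eps^{\dim V-1}/H(V)$, for some $q'\leq\min\{Q,\eps/\delta_V(\HH)\}$. This is at most $1$ if $V=\{0\}$ or $q'<1$. Otherwise $V$ is close to $(\lfloor q'\rfloor,f(x^*))$, and the term is again bounded. Hence, $(Q/\eps)D_*\ll1$.

Let $\mc J_t$ be the family of dyadic intervals of length in $(\ell_t/2,\ell_t]$ that meet $I$. For $J\in\mc J_t$ let $\mu_t(J):=\inf_{J\cap I}\mu_t$. We have shown that, for some $c'>0$,
\begin{equation}\label{eq:local}
\Vol\mc E_t\ll2^{-c't},\qquad\Vol(\mc A_t\cap J\setminus\mc E_t)\ll(\mu_t(J)+2^{-c't})\Vol J.
\end{equation}
Fix $R>0$ and let $F:=\{x\in I:\sum_t\mu_t(x)\leq R\}$. Finitely many dyadic intervals with a common point are nested. If each of them meets $F$, they therefore have a common point in $F$. It follows that
$$\sum_t\sum_{J\in\mc J_t,\ J\cap F\neq\emptyset}\mu_t(J)\bs1_J\leq R$$
everywhere. Integrating and using (\ref{eq:local}), we get $\sum_t\Vol(\mc A_t\cap F)<\infty$. Since $R$ is arbitrary, the Borel--Cantelli lemma gives the claim.

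\subsection{The divergence part}

Since $\Psi$ is largest for $\theta=1/2$, we use this value. Let $q_0\in\N$, and let $F$ be a non-empty compact set of irrational numbers in the interior of $I$ such that
\begin{equation}\label{eq:F}
\|qf(x)\|\geq\psi(q)\qquad\text{for all }x\in F\text{ and }q\geq q_0.
\end{equation}
By inner regularity, it suffices to show that $\sum_q\Psi(q,f(x))<\infty$ for almost every $x\in F$. Dirichlet's theorem and (\ref{eq:F}) give $\psi(q)\to0$. For large $u\in\N$ we set
$$Q_u:=\max\{q:\psi(q)\geq2^{-u}\},\qquad\mc T_u:=\{t\geq0:2^{-u}\leq\psi(2^t)<2^{1-u}\},$$
$$\beta_u(x):=\min\Big\{1,\sum_{t\in\mc T_u}2^t\Psi(2^t,f(x))\Big\}.$$
By Cauchy condensation, it is enough to prove that
\begin{equation}\label{eq:goal}
\sum_u\int_F\beta_u(x)\,dx<\infty.
\end{equation}

We call $(q,\bs p)\in\Z^{n+1}$ a \emph{$u$-point} if $q_0\leq q\leq Q_u$, $\xi:=p_1/q\in I$, and $|qf(\xi)-\bs p|_\infty\leq2^{-u-1}$. By (\ref{eq:F}), the distance from $\xi$ to $F$ is then $\gg2^{-u}/q$. We call the components of $I\setminus F$ \emph{gaps}. For a gap $G$, let $q_u(G)$ be the least $q$ among the $u$-points with $\xi\in G$, and let $r_u(G):=2^{-u}/q_u(G)$. If there is no such point, let $r_u(G):=0$. Note that $r_u(G)\ll\Vol G$.

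If $u<u'$, a $u'$-point either has $q>Q_u$ or is itself a $u$-point. So $q_u(G)\leq q_{u'}(G)$ whenever both are defined. The non-zero terms of the sequence $r_u(G)$ thus decay geometrically, and
\begin{equation}\label{eq:gaps}
\sum_G\sum_ur_u(G)\ll\sum_G\Vol G\ll1.
\end{equation}

\begin{lem}\label{lem:point}
Let $u$ be large and let $\eps:=2^{-u}$. Let $x_0\in I$ and $x\in F$ satisfy $|x-x_0|\leq\eps^{1/2}$ and $\beta:=\beta_u(x_0)\geq\eps^{1/4}$. Then, there is a $u$-point with $|x-\xi|\ll\eps/(\beta q)$.
\end{lem}

\begin{proof}
We write the vectors of $\R^{n+1}$ as $q\tilde f(x)+b\tilde f'(x)+(0,0,\bs w)$, so that $q$ is the first coordinate. Let
$$K(Q):=\{|q|\leq Q,\ |b|\leq\eps^{1/2},\ |\bs w|_\infty\leq\eps\},\qquad\mc N:=\#(\Z^{n+1}\cap K(Q_u)).$$
We first show that $\mc N\gg\eps^{-1/2}\beta$.

For $t\in\mc T_u$ let $V_t$ attain the maximum in $\Psi(2^t,f(x_0))$. Both $\tilde f(x)-\tilde f(x_0)$ and $\eps^{1/2}\tilde f'(x)$ are vectors in $\tilde\HH$ of length $O(\eps^{1/2})$. Hence, $V_t$ contains vectors
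$$v_t=2^t\tilde f(x)+O(\eps),\qquad v_t'=\eps^{1/2}\tilde f'(x)+O(\eps).$$
These two vectors and the ball of radius $\eps$ lie in a bounded dilate of $K(2^t)$, and $|v_t\wedge v_t'|\gg2^t\eps^{1/2}$. Therefore,
$$\nu_t:=\frac{\Vol(K(2^t)\cap V_t)}{H(V_t)}\gg\frac{2^t\eps^{1/2}\eps^{\dim V_t-2}}{H(V_t)}\gg\eps^{-1/2}2^t\Psi(2^t,f(x_0)).$$
Lemma \ref{lem:gon} $ii)$ gives $\nu_t\ll\mc N$ for each $t$. We need the same bound for the sum.

Let $R\geq1$, and let $t_1<\dotsb<t_k$ be elements of $\mc T_u$, congruent modulo $3$, with $\nu_{t_i}\geq\mc N/R$. By Lemma \ref{lem:gon} $ii)$, for each such $t$ all minima of $K(2^t)\cap V_t$ are $O(R)$. So $\Z^{n+1}\cap V_t$ has a fundamental domain in $C_1RK(2^t)$, for a constant $C_1\geq2$. Rounding $4C_1Rv_t$ to this lattice, we find an integer vector $z_t\in O(R)K(2^t)$ with first coordinate between $2C_1R2^t$ and $6C_1R2^t$. The first coordinates of the $2^k$ subset sums of $z_{t_1},\dotsc,z_{t_k}$ differ from each other by more than $2\cdot2^{t_1}$. So the translates of $K(2^{t_1})$ by these sums are disjoint. Each contains $\gg\mc N/R$ integer points, and all lie in $O(kR)K(Q_u)$. Lemma \ref{lem:gon} $i)$ gives $2^k\mc N/R\ll(kR)^{n+1}\mc N$, whence $k\ll\log2R$. Summing over dyadic $R$, we get $\sum_t\nu_t\ll\mc N$, as required.

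By Lemma \ref{lem:gon} $i)$, the body $\frac18K(Q_u)$ also contains $\gg\eps^{-1/2}\beta\geq\eps^{-1/4}$ integer points. Take two of them whose $b$-coordinates are nearest. Their difference $(q,\bs p)\neq\bs0$ satisfies, after a change of sign,
$$0\leq q\leq Q_u,\qquad|b|\ll\eps/\beta\leq\eps^{3/4},\qquad|\bs w|_\infty\leq\eps/4.$$
If $q=0$, it would have length $O(\eps^{3/4})$, which is impossible. Since $b=p_1-qx$ and $F$ is a compact set of irrationals, for large $u$ we have $q\geq q_0$ and $\xi=x+b/q\in I$. Finally, Taylor's formula gives $|qf(\xi)-\bs p|_\infty\leq\eps/4+O(b^2/q)\leq\eps/2$.
\end{proof}

Now, cut $I$ into intervals $J$ of length between $2^{-u/2-1}$ and $2^{-u/2}$, and let $\beta_u(J):=\max_J\beta_u$ (the function $\beta_u$ takes finitely many values). Suppose that $\beta_u(J)\geq2^{-u/4}$. By Lemma \ref{lem:point}, each $x\in F\cap J$ is within $O(r_u(G)/\beta_u(J))$ of an endpoint of some gap $G$. This distance is $O(2^{-3u/4})$. Hence, $\beta_u(J)\Vol(F\cap J)\ll\sum_Gr_u(G)$, where $G$ runs over the gaps with an endpoint within $2^{-u/2}$ of $J$. Each gap occurs for $O(1)$ intervals $J$, and so
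$$\int_F\beta_u(x)\,dx\ll2^{-u/4}+\sum_Gr_u(G).$$
Together with (\ref{eq:gaps}), this proves (\ref{eq:goal}) and Theorem \ref{thm:main}.

\section{Proof of Proposition \ref{prop:count}}\label{sec:count}

\subsection{Non-divergence}

Let $\mc F$ be the space of polynomials of degree at most $2n$ in the coordinates of $\tilde f$ and $\tilde f'$. We use the results of Kleinbock and Margulis in the following form.

\begin{lem}\label{lem:KM}
For every point in the domain of $f$ there are an interval $I$ centred at it and $\alpha>0$ such that the following hold uniformly for $Y\geq1$.
\begin{itemize}
\item[$i)$] If $\phi\in\mc F$, then $\Vol\{x\in I:|\phi(x)|<Y^{-1}\max_I|\phi|\}\ll Y^{-\alpha}$.
\item[$ii)$] Let $F_x$, for $x$ in the domain of $f$, be positive definite quadratic forms on $E$ with coefficients in $\mc F$. Write $\det_xU$ for the covolume of $\Lambda\cap U$ with respect to $F_x$, and let
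$$\varrho:=\min_{U\neq\{0\}\text{ rational}}\ \max_{x\in I}\,({\det}_xU)^{1/\dim U}.$$
Then, $\Vol\{x\in I:F_x(z)^{1/2}<\varrho/Y\text{ for some }z\in\Lambda\setminus\{0\}\}\ll Y^{-\alpha}$.
\end{itemize}
\end{lem}

\begin{proof}
The elements of $\mc F$ and the Gram determinants $(\det_xU)^2$ lie in a fixed finite-dimensional space of analytic functions. By \cite[Proposition 3.4]{KM}, they are uniformly good near the given point, that is, they satisfy a bound as in $i)$, in relative measure, on all subintervals of a fixed neighbourhood. This gives $i)$. For the forms $\varrho^{-2}F_x$, the covolume of every rational subspace is a good function with maximum at least $1$ on $I$. These are the hypotheses of \cite[Theorem 5.2]{KM}, whose conclusion is $ii)$.
\end{proof}

We fix this interval $I$, and we argue by induction on $\dim E$, for all $C$ at once. Throughout, $X$ is large and $Y:=X^{1/(12(n+4)^2)}$. Let $a_1,a_2\in\tilde\HH$ be orthonormal singular vectors for $s_1,s_2$. We set $p:=\langle a_1,\tilde f\rangle$, $p_2:=\langle a_2,\tilde f\rangle$, and $W:=pp_2'-p'p_2$. Then,
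\begin{equation}\label{eq:svd}
g=pv+L_2\tilde f,\qquad s_1s_2|W|\leq|g\wedge g'|\ll s_1s_2,
\end{equation}
where $v:=La_1$, and $L_2:=L-\langle a_1,\cdot\rangle v$ has norm $s_2$. Since $\tilde f$ is analytic and spans $\tilde\HH$, neither $p$ nor $W$ vanishes identically. By compactness, $\max_I|p|\gg1$ and $\max_I|W|\gg1$, uniformly in $a_1,a_2$.

\subsection{The case $s_2\leq X^{1/2}$}

This case includes $\dim E\leq1$. Let $\ell:=1/X$, and let $\mc E$ be the $\ell$-neighbourhood of $\{x\in I:|p(x)|<1/Y\}$. On $\mc E\cap I$ we have $|p|<2/Y$, so part $i)$ follows from Lemma \ref{lem:KM}.

Let $x\in I\setminus\mc E$ with $N_C(x)>0$. Let $K$ be the closed $C$-neighbourhood of the segment $[-C,C]g(x)$, and let $V$ be the span of $\Lambda\cap K$. Lemma \ref{lem:gon} $ii)$ gives $\#(\Lambda\cap K)\ll(1+|g(x)|)/\det V$. Each point contributes $O(1/(1+|g(x)|))$ to $N_C(x)$, whence $N_C(x)\ll1/\det V$.

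Since $N_C(x)>0$, we have $|\pi_Vg(x)|\leq C^2$. By (\ref{eq:svd}), it follows that $|\pi_Vv|\ll YX^{1/2}$, and so $|\pi_VL|\leq X$. Thus, $|\pi_Vg(x_0)|\ll1$ whenever $|x-x_0|\leq\ell$. We conclude that $N_C(x)\ll D(x_0,C',\ell)$, which proves part $ii)$.

\subsection{The case $s_2>X^{1/2}$}

Let $\rho:=s_2^{-2/3}<X^{-1/3}$. We consider the ellipsoids
$$K_x:=\{bg(x)+b'\rho g'(x)+w:b^2+b'^2+|w|^2\leq1\}\subset E.$$
The associated norm is given by $|z|_x^2=\langle G_x^{-1}z,z\rangle$, where $G_x:=\mathrm{Id}+gg^T+\rho^2g'g'^T$ at the point $x$. Note that
$$\det G_x=1+|g|^2+\rho^2|g'|^2+\rho^2|g\wedge g'|^2.$$
So $\Delta:=\max_I\det G_x\ll(\rho s_1s_2)^2$. The forms $F_x(z):=|z|_x^2\det G_x/\Delta$ are given by a constant multiple of the adjugate of $G_x$, and their coefficients lie in $\mc F$. Let $\varrho$ be as in Lemma \ref{lem:KM}, and let $U$ attain the minimum that defines it.

We call $x$ \emph{regular} if $[x-4\rho,x+4\rho]\subset I$, $|p(x)|\geq1/Y$, $|W(x)|\geq1/Y$, and $F_x^{1/2}\geq\varrho/Y$ on $\Lambda\setminus\{0\}$. For such $x$, (\ref{eq:svd}) gives
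\begin{equation}\label{eq:norms}
F_x(z)^{1/2}\leq|z|_x\ll YF_x(z)^{1/2}.
\end{equation}
We cut $I$ into cells of length between $\rho$ and $2\rho$. Let $\mc E_0$ be the union of the cells without regular points. By Lemma \ref{lem:KM}, $\Vol\mc E_0\ll Y^{-\alpha}+\rho$. In every other cell we choose a regular point $x$.

We now flatten the curve near $x$. For $|y-x|\leq4\rho$ we have $p(y)/p(x)\in[1/2,2]$. By (\ref{eq:svd}), the curve $y\mapsto g(y)p(x)/p(y)$ equals $p(x)v+p(x)L_2(\tilde f/p)(y)$, so its second derivative is $O(Y^2s_2)$. Hence, for $|t|\leq4$,
\begin{equation}\label{eq:flat}
\frac{p(x)}{p(x+\rho t)}\,g(x+\rho t)=g(x)+th+O(Y^2X^{-1/6}),\qquad h:=\rho g'(x)-\frac{\rho p'(x)}{p(x)}g(x).
\end{equation}
Both the error term and $\rho p'(x)/p(x)$ tend to $0$ as $X\to\infty$. For $z\in E$ let
$$\phi_{C,T}(z):=\Vol\{(a,t)\in[1/C,C]\times[-T,T]:|z-a(g(x)+th)|\leq C\},$$
and let $\Phi_{C,T}:=\sum_{z\in\Lambda}\phi_{C,T}(z)$. Rescaling the variable $a$, we deduce from (\ref{eq:flat}) that
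\begin{equation}\label{eq:compare}
\int_{x-2\rho}^{x+2\rho}N_C\ll\rho\,\Phi_{2C,2},\qquad\rho\,\Phi_{4C,4}\ll\int_{x-4\rho}^{x+4\rho}N_{8C}.
\end{equation}
These inequalities use only (\ref{eq:flat}). So they remain true after an orthogonal projection, for any lattice in the image. We distinguish two cases.

\medskip
\noindent Case $a$: $\varrho\geq Y^{-n-3}$. Only the lattice points in a bounded dilate of $K_x$ contribute to $\Phi_{2C,2}$. By regularity and (\ref{eq:norms}), there are $O(Y^{(n+1)(n+4)})$ of them. The map $(a,t)\mapsto a(g(x)+th)$ is injective, takes values in a plane, and has Jacobian
$$a|g(x)\wedge h|\gg\rho s_1s_2/Y\geq s_1X^{1/6}/Y.$$
Therefore, $\Phi_{2C,2}\ll X^{-1/12}/s_1\ll X^{-1/12}D_*$, where we used the term $V=\{0\}$ of $D_*$. Summing (\ref{eq:compare}) over the cells, we obtain the claim with $\mc E=\mc E_0$ and $\ell=X^{-1/4}$.

\medskip
\noindent Case $b$: $\varrho<Y^{-n-3}$. With respect to $F_x$, the lattice $\Lambda\cap U$ has covolume at most $\varrho^{\dim U}$ and first minimum at least $\varrho/Y$. Its last minimum is thus $O(\varrho Y^n)$. By (\ref{eq:norms}) and Lemma \ref{lem:gon} $ii)$, it has a fundamental domain $\mc D\subset U\cap Y^{-1}K_x$.

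Each $w\in\mc D$ has the form $bg(x)+b'h+w'$, with $|b|,|b'|,|w'|\ll1/Y$. The substitution $(a,at)\mapsto(a+b,at+b')$ shows that $\phi_{2C,2}(z)\ll\phi_{4C,4}(z+w)$. We average over $w\in\mc D$ and sum over $z\in\Lambda$. This gives
$$\Phi_{2C,2}\ll\frac1{\det U}\sum_{\bar z\in\pi_U\Lambda}\int_U\phi_{4C,4}(\bar z+w)\,dw\ll\frac{\bar\Phi_{4C,4}}{\det U}.$$
Here and below, a bar indicates that we have applied $\pi_U$, so that the data are $U^\perp$, $\pi_U\Lambda$ and $\pi_UL$. By (\ref{eq:compare}),
\begin{equation}\label{eq:descent}
\int_{x-2\rho}^{x+2\rho}N_C\ll\frac1{\det U}\int_{x-4\rho}^{x+4\rho}\bar N_{8C}.
\end{equation}

The subspace $U$ does not depend on $x$. So we can apply the inductive hypothesis to the projected data, with $8C$ and $X^{1/4}$ in place of $C$ and $X$. We obtain $\ell\geq X^{-1/4}\geq6\rho$ and a set $\bar{\mc E}$. Since $\bar s_2\leq s_2$, this set is a union of intervals of length at least $\rho$. Let $\mc E$ be the union of $\mc E_0$ and the closed $6\rho$-neighbourhood of $\bar{\mc E}$. Then $\Vol\mc E\ll\Vol\mc E_0+\Vol\bar{\mc E}$, and part $i)$ holds.

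Consider the cells that meet $[x_0-\ell,x_0+\ell]\setminus\mc E$. The corresponding intervals $[x-4\rho,x+4\rho]$ have bounded overlap and lie in $I\cap[x_0-2\ell,x_0+2\ell]\setminus\bar{\mc E}$. We sum (\ref{eq:descent}) over these cells, and we use the inductive hypothesis at $O(1)$ points within $2\ell$ of $x_0$. The rational subspaces $\bar V$ of $U^\perp$ correspond to the rational subspaces $V=U\oplus\bar V$ of $E$, with $\det V=\det U\det\bar V$ and $\pi_V=\pi_{\bar V}\pi_U$. Moreover, if $\ell|\pi_VL|\leq1$, then $\pi_Vg$ varies by $O(1)$ within distance $2\ell$ of $x_0$. Part $ii)$ follows, with a larger constant $C'$, and the induction is complete.

\section{Proof of Proposition \ref{prop:generic}, Theorem \ref{thm:affine}, and Theorem \ref{thm:inherit} $i)$, $ii)$}

\subsection{The sufficient conditions}

As in \cite{HL} and \cite{Hua}, we pass to a dual count. Let $\psi$ be any positive function and let $\lambda>0$. Exchanging the order of summation, we find
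\begin{equation}\label{eq:swap}
\sum_q\psi(q)^n\,\#\left\{\bs j\in\Z^m:|\bs j|\leq\frac1{\lambda\psi(q)},\ \|\bs B\bs j\|\leq\frac{\lambda^n}q\right\}\leq\sum_q\psi(q)^n+\sigma(\bs B),
\end{equation}
where $q$ may range over any subset of $\N$.

For $P=(\bs k,\bs j)\in\Z^{d+1}\times\Z^m$ we set $[P]:=|\bs k+\tilde{\bs A}\bs j|$. If $\bs y=(\bs x,\tilde{\bs x}\tilde{\bs A})$, then $\langle P,\tilde{\bs y}\rangle=\tilde{\bs x}(\bs k+\tilde{\bs A}\bs j)$. Hence, each $P\in V^\perp$ satisfies $|\langle P,\tilde{\bs y}\rangle|\leq|P||\tilde{\bs y}|\delta_V(\bs y)$ and $[P]\ll|P|\delta_V(\HH)$. We apply Lemma \ref{lem:gon} $ii)$ to $V^\perp$ and to the ball of radius $1/\psi(q)$. This gives, for a constant $C$,
\begin{equation}\label{eq:dual}
\Psi(q,\bs y)\ll\psi(q)^n\,\#\left\{P:|P|\leq\frac1{\psi(q)},\ [P]\leq\frac{C\psi(q)^{\theta-1}}q,\ |\langle P,\tilde{\bs y}\rangle|\leq\frac{|\tilde{\bs y}|}q\right\}.
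\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:generic}]
Only the convergence case needs an argument. Fix $\omega<\omega'<n$, and choose $\theta$ with $\omega+1-\theta<\omega'$. We may enlarge $\psi$ so that $\psi(q)\geq q^{-1/\omega'}$. A non-zero $P$ counted in (\ref{eq:dual}) satisfies $\psi(q)^\omega\ll[P]\ll\psi(q)^{\theta-1}/q$, which is impossible for large $q$. So $\Psi(q,\bs y)\ll\psi(q)^n$ for large $q$, and Theorem \ref{thm:main} applies.
\end{proof}

From now on, $\theta=1/2$.

\begin{proof}[Proof of Theorem \ref{thm:inherit} $ii)$]
Let $l:=l(\mc M)$. Almost every point of $\mc M$ has a bounded neighbourhood $\Omega$ such that
\begin{equation}\label{eq:sublevel}
\Vol\{\bs y\in\Omega:|\tilde{\bs x}\bs v|\leq\eta|\bs v|\}\ll\eta^{1/l}\qquad(\bs v\in\R^{d+1}\setminus\{\bs0\},\ \eta>0).
\end{equation}
Indeed, by compactness, for each unit vector $\bs v$ some directional derivative of $\tilde{\bs x}\bs v$ of order at most $l$ is $\gg1$ throughout a fixed small chart. Then (\ref{eq:sublevel}) follows from the usual sublevel estimate in one variable and Fubini's theorem.

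Let $\psi$ be non-increasing with $\sum_q\psi(q)^n<\infty$. We may assume that $\psi(q)\geq q^{-1/(n-1/4)}$. Let $\mc P(q,i)$ be the set of $P$ with $|P|\leq1/\psi(q)$ and $[P]\leq2^i/q$. By (\ref{eq:dual}) and (\ref{eq:sublevel}),
$$\int_\Omega\Psi(q,\bs y)\,d\bs y\ll\psi(q)^n\sum_{1\leq2^i\ll\psi(q)^{-1/2}}2^{-i/l}\,\#\mc P(q,i).$$
Each $P$ lies within $[P]$ of the $m$-dimensional space $\tilde\HH^\perp$. So the exterior product of any $m+1$ elements of $\mc P(q,i)$ has norm $O(\psi(q)^{-m-1/2}/q)$. Since $m\leq n-1$, this is less than $1$ for large $q$. Hence, $\mc P(q,i)$ spans a space of dimension at most $m$. We apply Lemma \ref{lem:gon} $i)$ in this space, with $R=\lambda:=2^{i/(n+1)}$. For large $q$ the vector $\bs j$ determines $P$, and we get
$$\#\mc P(q,i)\ll\lambda^m\,\#\left\{\bs j:|\bs j|\leq\frac1{\lambda\psi(q)},\ \|\tilde{\bs A}\bs j\|\leq\frac{\lambda^n}q\right\}.$$
Summing over large $q$ by means of (\ref{eq:swap}), we obtain
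$$\int_\Omega\sum_q\Psi(q,\bs y)\,d\bs y\ll\Big(\sum_q\psi(q)^n+\sigma(\tilde{\bs A})\Big)\sum_{i\geq0}2^{i\left(\frac m{n+1}-\frac1l\right)}.$$
This is finite because $lm\leq n$. We conclude by Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{thm:affine} $ii)$]
Let $\bs x$ range over a bounded set, and let $\bs y=(\bs x,\tilde{\bs x}\tilde{\bs A})$. If $\|q\bs y\|<\psi(q)$, there is $\bs a\in\Z^d$ with
\begin{equation}\label{eq:slice}
|q\bs x-\bs a|_\infty<\psi(q),\qquad|\bs a|\ll q,\qquad\|q\bs\alpha_0+\bs a\bs A\|\ll\psi(q).
\end{equation}
We apply parts $i)$ and $iii)$ of Lemma \ref{lem:gon} to the lattice $\{(\bs a,\bs a\bs A+\bs b):\bs a\in\Z^d,\ \bs b\in\Z^m\}$. They show that the number of such $\bs a$ is
$$\ll q^d\psi(q)^m\,\#\{\bs j:|\bs j|\leq1/\psi(q),\ \|\bs A\bs j\|\leq1/q\}.$$
Each $\bs a$ accounts for a set of $\bs x$ of measure $O((\psi(q)/q)^d)$. The claim follows from (\ref{eq:swap}), with $\lambda=1$, and the Borel--Cantelli lemma.
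\end{proof}

\subsection{The necessary conditions}

Let $\bs B$ be $\tilde{\bs A}$ or $\bs A$, and suppose that $\sigma(\bs B)=\infty$. Let $0<\lambda<1$. For $t\geq0$, let $\bs j_t$ be a shortest non-zero integer vector with $\|\bs B\bs j_t\|\leq\lambda2^{-t}/(n+1)$. We set
$$\psi_\lambda(q):=\lambda/|\bs j_t|\qquad\text{for }2^{t-1}<q\leq2^t.$$
This function is non-increasing and at most $\lambda$. The vectors $\bs j$ with $\|\bs B\bs j\|\leq\lambda2^{-t-1}/(n+1)$ are at distance at least $|\bs j_t|$ from each other. As $n>m$, the sum of $|\bs j|^{-n}$ over the non-zero ones is $O(|\bs j_t|^{-n})$. Therefore, $\sigma(\bs B)\ll_\lambda1+\sum_t2^t|\bs j_t|^{-n}$, and so
\begin{equation}\label{eq:div}
\sum_q\psi_\lambda(q)^n=\infty.
\end{equation}
We put $\lambda_k:=4^{-k}$ for $k\in\N$.

\begin{proof}[Proof of Theorem \ref{thm:inherit} $i)$]
Take $\bs B=\tilde{\bs A}$, and let $2^{t-1}<q\leq2^t$. Complete $\bs j_t$ to a vector $P$ with $[P]\leq\lambda2^{-t}$. The hyperplane $V=P^\perp$ has $H(V)\ll|\bs j_t|$ and $\delta_V(\HH)\leq[P]/|P|\leq\psi_\lambda(q)/q$. Hence, whenever $\psi(q)\geq\psi_\lambda(q)$, we have
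$$\Psi(q,\bs y)\gg\psi_\lambda(q)^n/\lambda\qquad\text{for all }\bs y\in\HH.$$
By (\ref{eq:div}), we can choose $b_k$ with $\sum_{q\leq b_k}\psi_{\lambda_k}(q)^n\asymp2^{-k}$. Note that $b_k\to\infty$. The function $\psi(q):=\max\{\psi_{\lambda_k}(q):b_k\geq q\}$ is non-increasing, and $\sum_q\psi(q)^n<\infty$. On the other hand, $\sum_q\Psi(q,\bs y)\gg2^k$ for all $k$. By Theorem \ref{thm:main}, almost every point of $\mc M$ lies in $\Sn(\psi)$.
\end{proof}

Since $l(\HH)=1$, parts $i)$ and $ii)$ of Theorem \ref{thm:inherit} give Theorem \ref{thm:affine} $i)$.

\begin{proof}[Proof of necessity in Theorem \ref{thm:affine} $ii)$]
Take $\bs B=\bs A$. By part $i)$, we may assume that $\sigma(\tilde{\bs A})<\infty$. Let $\HH_0$ be the part of $\HH$ above $[0,1]^d$, and let $\mc Q_\lambda$ be the set of $q$ such that $\|q\bs y\|<\psi_\lambda(q)$ for some $\bs y\in\HH_0$. We show that this set is thin.

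Let $q\in\mc Q_\lambda\cap(2^{t-1},2^t]$. Multiplying the last vector in (\ref{eq:slice}) by $\bs j_t$, we get $\|q\bs\alpha_0\bs j_t\|\ll\lambda$. By parts $i)$ and $iii)$ of Lemma \ref{lem:gon} in dimension $2$, the number of such $q$ is
$$\ll\lambda2^t\,\#\{r\in\Z:|r|\leq1/\lambda,\ \|r\bs\alpha_0\bs j_t\|\leq2^{-t}\}.$$
For each of these $r$, the vector $\bs j=r\bs j_t$ satisfies $|\bs j|\leq1/\psi_\lambda(2^t)$ and $\|\tilde{\bs A}\bs j\|\leq2^{-t}$. So (\ref{eq:swap}), over the range $q\leq2b$, yields
$$\sum_{q\in\mc Q_\lambda,\ q\leq b}\psi_\lambda(q)^n\ll\lambda\Big(\sum_{q\leq b}\psi_\lambda(q)^n+\sigma(\tilde{\bs A})\Big).$$
This time we choose $b_k$ with $\sum_{q\leq b_k}\psi_{\lambda_k}(q)^n\asymp2^k$. Let $\psi_*(q):=\max\{\psi_{\lambda_k}(q):b_k\geq q\}$. Let $\psi(q)$ be the maximum of $q^{-2}$ and of the numbers $\psi_{\lambda_k}(q)$ with $b_k\geq q$ and $q\in\mc Q_{\lambda_k}$. Then $\sum_q\psi(q)^n<\infty$, and $\HH_0\cap\Sn(\psi_*)\subset\Sn(\psi)$. Since $\psi_*$ is non-increasing and $\sum_q\psi_*(q)^n=\infty$, Theorem \ref{thm:main} shows that almost every point of $\HH_0$ lies in $\Sn(\psi)$.
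\end{proof}

\section{Proof of Theorem \ref{thm:inherit} $iii)$}

We construct $\HH$ as a limit of rational subspaces of dimension $d$. Each of them is especially near to $\HH$ along a hyperplane that osculates our curve. For a closed cube $\mc C\subset(0,1)^{(d+1)\times m}$, let $\bar\sigma(\mc C)$ be the mean value of $\sigma$ on $\mc C$. It is finite, since $d\geq1$ and $n>m$.

\begin{lem}\label{lem:cube}
Let $\mc C$ be such a cube, let $\bs\xi\in\R^{d+1}$ be a column with $1\leq|\bs\xi|\leq2^d$, and let $\gamma\geq1\geq\eta>0$. Let $N$ be sufficiently large and set $\eps:=\gamma N^{-n-1}$. Then, there are a matrix $\bs R$, each of whose columns is rational with denominator at most $2N$, and a row $\bs u\in[0,1]^m$, such that the cube
$$\mc C':=\bs R+\eps\bs\xi\bs u+[-\eta\eps,\eta\eps]^{(d+1)\times m}$$
lies in $\mc C$ and satisfies $\bar\sigma(\mc C')\leq\bar\sigma(\mc C)+O_n(1/\gamma)$.
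\end{lem}

\begin{proof}
Take distinct primes $p_1,\dotsc,p_m\in[N,2N]$. Let $\omega_\nu:=2^{-\nu/m}$ and $u_\nu:=\omega_\nu N/p_\nu$. Choose $\bs R$ uniformly at random among the matrices for which $\mc C'\subset\mc C$ and whose $\nu$-th column lies in $p_\nu^{-1}\Z^{d+1}$ for all $\nu$. Then choose $\bs B=\bs R+\eps\bs\xi\bs u+\bs Z$ uniformly in $\mc C'$. It suffices to bound the expectation of $\sigma(\bs B)$. As $N\to\infty$, the law of $\bs B$ tends to the uniform law on $\mc C$.

For $\bs j\neq\bs0$, let $D$ be the product of the primes $p_\nu$ with $p_\nu\nmid j_\nu$. Modulo $1$, the vector $\bs R\bs j$ lies in $(D^{-1}\Z/\Z)^{d+1}$. By the Chinese remainder theorem, it takes each value with probability $O_{\mc C}(D^{-d-1})$, and it is non-zero if $D>1$. Also, $|(\bs B-\bs R)\bs j|\leq C\eps|\bs j|$, where $C$ depends only on $n$.

If $2C\eps|\bs j|>1/D$, then $\bs Z\bs j$ has an independent summand that is uniform on a cube of side $\gg\eta/D$. So $\bs B\bs j$ has density $O_{\mc C,\eta}(1)$ modulo $1$. If $2C\eps|\bs j|\leq1/D$ and $D>1$, then $\|\bs B\bs j\|\geq\|\bs R\bs j\|/2$. In both cases the expectation of $\|\bs B\bs j\|^{-3/2}$ is $O_{\mc C,\eta}(1)$, uniformly in $\bs j$ and $N$. By uniform integrability and dominated convergence, these $\bs j$ contribute $\bar\sigma(\mc C)+o(1)$ as $N\to\infty$.

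In the remaining case $j_\nu=p_\nu k_\nu$ for all $\nu$, and $\|\bs B\bs j\|=|\bs v+\bs Z\bs j|_\infty$ with $\bs v:=\eps N\langle\bs\omega,\bs k\rangle\bs\xi$. The vector $\bs Z\bs j$ has length $O(r)$ and density $O(r^{-d-1})$, where $r=\eta\eps|\bs j|$. Hence, the expectation of $\|\bs B\bs j\|^{-1}$ is $O_n(1/|\bs v|)$, and these $\bs j$ contribute
$$\ll_n\frac1\gamma\sum_{\bs k\neq\bs0}\frac1{|\bs k|^n|\langle\bs\omega,\bs k\rangle|}.$$
By Liouville's inequality, the numbers $\langle\bs\omega,\bs k\rangle$ with $|\bs k|\leq K$ are $\gg K^{1-m}$ apart. So the sum of $|\langle\bs\omega,\bs k\rangle|^{-1}$ over $0<|\bs k|\leq K$ is $O(K^{m-1}\log2K)$, and the last series converges.
\end{proof}

Let $\tau:=m/(n+1)$. The hypothesis $dm>n$ means that $d\tau\geq1$. For $i\geq2$ we write $i=2^k+r$ with $0\leq r<2^k$, and we set
$$x_i:=r2^{-k},\qquad\eta_i:=2^{-kd},\qquad\gamma_i:=2^kk^{1+\tau},\qquad\kappa_i:=2^{-k}k^{-2-\tau}.$$
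Let $\bs\xi_i$ be the coefficient vector of the polynomial $(x-x_i)^d$. We apply Lemma \ref{lem:cube} successively with $\bs\xi_i,\gamma_i,\eta_i$, and with numbers $N_i$ that grow sufficiently fast. This gives $\eps_i$, $\bs R_i$, and nested cubes that shrink to a matrix $\tilde{\bs A}$. Since $\sum_i1/\gamma_i<\infty$, the means of $\sigma$ on these cubes are bounded. As $\sigma$ is lower semicontinuous, $\sigma(\tilde{\bs A})<\infty$. So the subspace (\ref{eq:H}) is of Khintchine type.

Let $f(x)$, for $0<x<1$, be the point of $\HH$ above $(x,\dotsc,x^d)$. This curve spans $\HH$. The rational subspaces $V_i:=\{(\bs z,\bs z\bs R_i):\bs z\in\R^{d+1}\}$ satisfy
$$H(V_i)\ll N_i^m,\qquad\delta_{V_i}(\HH)\leq C\eps_i,\qquad\delta_{V_i}(f(x))\leq C\eps_i\left(|x-x_i|^d+\eta_i\right),$$
where $C$ depends only on $n$. For $b=0,\dotsc,k$ we define $Q_{i,b},\psi_{i,b}>0$ by
$$Q_{i,b}\psi_{i,b}^n=\kappa_i,\qquad\psi_{i,b}/Q_{i,b}=2C\eps_i2^{-bd}.$$
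We take $N_i$ so large that $\psi_{i,b}\leq\eta_i^2$, and that $Q_{i,b}/2$ exceeds $2$ and all $Q_{i',b'}$ with $i'<i$. The function $\psi(q):=\max\{\psi_{i,b}:Q_{i,b}\geq q\}$ is non-increasing, and
$$\sum_q\psi(q)^n\leq\sum_i(k+1)\kappa_i<\infty.$$

Fix $x\in(0,1)$. For each $i$ let $b\leq k$ be the largest integer with $|x-x_i|\leq2^{-b}$. Then $V_i$ is close to $(q,f(x))$ for all $q\leq Q_{i,b}$. Since $(\psi_{i,b}N_i)^{n+1}\asymp\kappa_i\gamma_i2^{-bd}$, we get
$$\sum_{Q_{i,b}/2<q\leq Q_{i,b}}\Psi(q,f(x))\gg\frac{\kappa_i}{(\psi_{i,b}N_i)^m}\asymp\kappa_i^{1-\tau}\gamma_i^{-\tau}2^{bd\tau}\geq\frac{2^{b-k}}{k^2}\gg\frac1{k^2(1+|2^kx-r|)}.$$
These ranges of $q$ are disjoint. The sum of the last expression over $0\leq r<2^k$ is $\gg1/k$. Hence, $\sum_q\Psi(q,f(x))=\infty$ for all $x\in(0,1)$. By Theorem \ref{thm:main}, almost every point of the curve lies in $\Sn(\psi)$, and the curve is not of Khintchine type.

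\section{Proof of Theorem \ref{thm:planar}}

We pass to the dual curve, as in \cite{VV}. We then use the majorant principle (see \cite[Chapter 7]{Mon}) to bound a mean square over large denominators by one over small denominators.

It suffices to treat the graph of a smooth function $f$ over a compact interval $I$ near which $f''\neq0$. Let $w\geq0$ be a smooth function, equal to $1$ near $I$ and supported in a slightly larger interval. For $q,M\in\N$ let
$$Z(q,M):=\sum_{\substack{a\in\Z\\\|qf(a/q)\|\leq1/(2M)}}w\Big(\frac aq\Big),\qquad S_M(q):=\sum_{j=1}^M\Big(1-\frac jM\Big)\sum_{a\in\Z}w\Big(\frac aq\Big)e\Big(jqf\Big(\frac aq\Big)\Big).$$
Using the Fej\'er kernel in one direction, and the bound $\sum_{j=1}^M(1-j/M)e(jx)\ll\min\{M,\|x\|^{-1}\}$ in the other, we find
\begin{equation}\label{eq:ZS}
Z(q,M)\ll\frac{q+|S_M(q)|}M,\qquad|S_M(q)|\ll\sum_{1\leq2^i\leq M}2^iZ(q,2^i).
\end{equation}

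Define $f^*$ and $w^*$ by $f^*(f'(x))=xf'(x)-f(x)$ and $w^*(f'(x))=w(x)|f''(x)|^{-1/2}$, with $w^*=0$ elsewhere. By Poisson summation, the sum over $a$ in $S_M(q)$ equals $q\sum_k\int w(x)e(q(jf(x)-kx))\,dx$. For $|k|\ll j$, stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Hor} evaluates the integral as
$$\zeta(qj)^{-1/2}w^*(k/j)e(-qjf^*(k/j))+O((qj)^{-3/2}),$$
where $\zeta=e(\pm1/8)$ is fixed. For the other $k$ it is $O((qk)^{-2})$. Hence,
\begin{equation}\label{eq:phase}
S_M(q)=\zeta q^{1/2}T_M(q)+O\big((M/q)^{1/2}\big),
\end{equation}
where, for all $q\in\Z$, we put
$$T_M(q):=\sum_{j=1}^M\Big(1-\frac jM\Big)j^{-1/2}\sum_{k\in\Z}w^*\Big(\frac kj\Big)e\Big(-qjf^*\Big(\frac kj\Big)\Big).$$
Trivially, $|T_M(q)|\ll M^{3/2}$, and so $Z(q,M)\ll q/M+(qM)^{1/2}$. As $Z$ is non-increasing in $M$, this gives the first of the two bounds
$$Z(q,M)\ll\frac qM+q^{2/3},\qquad\sum_{q\leq R}Z(q,M)\ll_\eps\frac{R^2}M+R^{1+\eps}.$$
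The second is the counting theorem of Vaughan and Velani \cite{VV}.

Let $K:=\lceil M^{6/5}\rceil$. By (\ref{eq:ZS}), these bounds give $|S_M(r)|\ll M^{9/5}$ for $1\leq r\leq K$, and $\sum_{r\leq K}|S_M(r)|/r\ll M^{6/5}\log2M$. Using (\ref{eq:phase}) for $r>0$, complex conjugation for $r<0$, and the trivial bound for $r=0$, we deduce that
$$\sum_{|r|\leq K}|T_M(r)|^2\ll M^3\log2M.$$
The coefficients of $T_M$ are non-negative, and so is the Fej\'er kernel. Expanding the square, we see that $\sum_{|r|\leq K}(1-|r|/K)|T_M(q+r)|^2$ is largest when $q=0$. Therefore,
\begin{equation}\label{eq:mean}
\sum_{Q<q\leq2Q}|T_M(q)|^2\ll QM^{9/5}\log2M\qquad\text{whenever }M\ll Q^{3/5}.
\end{equation}

Now, let $\sum_q\psi(q)^2<\infty$. We may assume that $\psi(q)\geq q^{-3/5}$. If $x\in I$ and $\|q(x,f(x))\|<\psi(q)$, there is an integer $a$ with $|x-a/q|<\psi(q)/q$ and $\|qf(a/q)\|\leq C\psi(q)$. For large $q$, let $M=M(q)$ be the largest power of $2$ with $C\psi(q)\leq1/(2M)$. By (\ref{eq:ZS}) and (\ref{eq:phase}), the set of such $x$ has measure
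$$\ll\frac{Z(q,M)}{qM}\ll\frac1{M^2}+\frac{|T_M(q)|}{M^2q^{1/2}}\ll\psi(q)^2+\frac{|T_M(q)|^2}{M^2q}.$$
If $M\leq q^{1/3}$, the last term is $O(\psi(q)^2)$ by the trivial bound. By (\ref{eq:mean}), its sum over the other $q$ is
$$\ll\sum_Q\sum_{M>Q^{1/3}}M^{-1/5}\log2M<\infty,$$
where $Q$ and $M$ run over the powers of $2$. The Borel--Cantelli lemma completes the proof.

\end{document}
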